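# Differential privacy and tracing in statistical estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

We characterize the sample complexity of $(\varepsilon,\delta)$-differential privacy for every statistical problem, up to a factor of $\log(1/\delta)$ when $\varepsilon$ is constant. The answer is the *tracing number* $N^*$. This is the size of the smallest pool of i.i.d. records from which an accurate algorithm can use a secret subset, so that an attacker who sees the pool and the output is unlikely to name a record that was used. We prove that $\Omega(\min\{N^*,1/\delta\})$ samples are necessary and $O(N^*\log(1/\delta)/\varepsilon)$ are sufficient, with no assumption on the dimension, the loss, or the model.

The upper bound comes from a mechanism we call Propose-Trace-Release. It runs the optimal membership attack on its own output and publishes that output only if the attack fails. We show that this is differentially private whatever algorithm produced the output.

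Three consequences follow. Every lower bound for approximate privacy over finite domains is witnessed by a fingerprinting code. Privacy on typical data can be upgraded to privacy on all data. Any $\delta\ll 1/n$ can be made arbitrarily small at a logarithmic cost in samples, where the known general conversion squares the sample size. The overhead $\log(1/\delta)/\varepsilon$ is optimal.

## 1 Introduction

The basic question of private statistics is how many samples a problem needs under differential privacy (DP). Liu, Kong and Oh [LKO22] set out to answer it with a single framework. They showed that resilience, a property from robust statistics, yields near-optimal private estimators for means, regression, covariances and principal components. Black-box versions followed [HKMN23, AUZ23]: a $d$-dimensional estimator that tolerates about $d/\varepsilon$ corrupted records can be made private.

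These conditions are sufficient, and in low dimensions they are also necessary [AUZ23]. In high dimensions, robustness of the estimate does not determine the cost of privacy. Estimating the $d$ marginals of a distribution on $\{0,1\}^d$ to constant error takes $O(\log d)$ samples even under a small constant fraction of corruptions, but $\tilde\Theta(\sqrt d)$ samples under approximate DP [BUV14].

We identify a quantity that does determine this cost. Our approach has three components.

**Tracing.** Many lower bounds for approximate DP come from an attack that inspects the output and names a record that was used [BUV14, DSSUV15]. The idea goes back to fingerprinting codes [BS98, Tar08]. We use the following game.

A *pool* is a dataset $S\in\mathcal X^N$. A *subsampling algorithm* draws a secret set $T\subseteq[N]$ of *members*, from a distribution that does not depend on $S$. It then produces a random output $y\in\mathcal Y$ using only $T$ and the records $S_T$. A *$j$-attack* is a possibly randomized rule that sees $(S,y)$ and accuses a set $K\subseteq[N]$ of at most $j$ indices. The attack *catches* the algorithm if $K\cap T\ne\emptyset$. Otherwise the algorithm *escapes*.

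The tracing number $N^*$ is the smallest pool size at which some subsampling algorithm is likely both to be correct and to escape any $1$-attack, on i.i.d. data from the model. Escaping is a much weaker requirement than DP. It concerns only typical datasets, and it may fail with constant probability.

**Resilience of the likelihood.** A statistic is resilient on a dataset if deleting a few records does not move it much [SCV18]. We apply this idea to the likelihood of the output. If deleting a record cannot make the observed output much less likely, then the output is weak evidence that the record was used. So on typical data, resilience of the likelihood lets an algorithm escape.

**Propose-Test-Release with an attack as the test.** The Propose-Test-Release method of Dwork and Lei [DL09], and its high-dimensional form in [LKO22], test whether the dataset is far from every dataset on which a privacy bound fails. We instead sample the output first and test that particular output, by attacking it. The test needs no sensitivity bound and no volume bound.

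**Contributions.** We prove that this procedure is always differentially private, and that it aborts only when an attack succeeds. Hence, if a problem has no private algorithm with a given sample size, every accurate algorithm for it can be traced. As in [LKO22], our concern is sample complexity, and the mechanism is not computationally efficient.

**Notations.** Let $[N]=\{1,\dots,N\}$. Two datasets are neighbors if they differ in one position. We write $\mathbb P_S$ for probability when the pool is fixed to $S$, and $X_{-\ell}$ for a tuple $X$ without its $\ell$-th entry. Logarithms are natural. Throughout, $\varepsilon\in(0,1]$, $\delta\in(0,1/2]$, and
$$k=k(\varepsilon,\delta)=2\left\lceil \varepsilon^{-1}\log(2/\delta)\right\rceil .$$

### 1.1 Main results and related work

The informal statements hide an arbitrarily small constant change in the success probability.

#### 1.1.1 The cost of privacy for an arbitrary problem

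**Theorem 1** (Characterization, Theorem 5 informal). *For every statistical problem, the sample complexity $n_{\rm priv}$ under $(\varepsilon,\delta)$-DP satisfies*
$$\Omega\big(\min\{N^*,1/\delta\}\big)\;\le\; n_{\rm priv}\;\le\; O\big(N^*\log(1/\delta)/\varepsilon\big).$$

The general equivalences known to us lose polynomial factors. Bun et al. [BGH+23] relate approximate DP to replicability up to a quadratic gap, which is unavoidable for that notion. Blanc, Pires and Pitassi [BPP26] show that privacy notions satisfying certain axioms are polynomially equivalent to DP. Other results treat particular families of problems, such as binary classification [ALMM19, MY26] and density estimation [AAB+26].

The factor $\log(1/\delta)/\varepsilon$ cannot be improved (Proposition 3.4(a)). For small $\varepsilon$, however, the two sides of Theorem 1 differ by $1/\varepsilon$, and we do not recover finer rates such as the $d/\alpha^2+d/(\alpha\varepsilon)$ of [LKO22]. We close this gap for distribution-free estimation problems in which privacy is not already free at $\varepsilon=1$ (Proposition 3.3). For general problems, no quantity independent of $\delta$ can close it (Proposition 3.4(b)).

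#### 1.1.2 Fingerprinting codes

**Theorem 2** (Fingerprinting is complete, Theorem 6 informal). *If a problem over finite domains needs more than $n$ samples under $(\varepsilon,\delta)$-DP, then it has a fingerprinting code for $\Omega(\varepsilon n/\log(1/\delta))$ users. The codewords are i.i.d. samples from a random distribution in the model.*

Bun, Ullman and Vadhan [BUV14] showed that codes imply lower bounds. Theorem 2 is a converse. The idea that codes and private mechanisms are dual objects is not new; see the discussion of counting queries in [Vad17, Section 5.3]. Our contribution is a converse that holds for every problem, uses only data drawn from the model, and starts from a lower bound at any $\delta$, however small.

For stochastic convex optimization in $\ell_p$ geometries with $p\le2$, the thresholds for privacy and for traceability were shown to coincide in [VHA+25]. We also obtain attacks from lower bounds proved by other methods. For example, every learner for a class of infinite Littlestone dimension can be traced in pools of any size (Corollary 4.2).

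#### 1.1.3 Privacy on typical data, and the choice of $\delta$

**Theorem 3** (Amplification, Theorem 7 informal). *Suppose an algorithm with $m$ samples satisfies the $(1,\,o(1/m))$-DP inequality, even if only in one direction and only on average over data from the model. Then the same problem can be solved under $(\varepsilon,\delta)$-DP with $O(m\log(1/\delta)/\varepsilon)$ samples.*

For algorithms that are already private in the worst case, the conversion through replicability in [BGH+23] reduces $\delta$ using roughly $m^2\log(1/\delta)/\varepsilon$ samples. Theorem 3 makes the dependence on $m$ linear.

Relaxations that ask for privacy only on typical data, such as random DP [HRW13], are strictly weaker as properties of an algorithm. Theorem 3 shows that, at constant $\varepsilon$ and failure probability $o(1/m)$, they save at most a factor $\log(1/\delta)$ in samples. The closest earlier conversion is that of Ghazi et al. [GKK+23]. It needs two-sided indistinguishability, at the target $\delta$, among all subsets obtained by deleting $O(\log(1/\delta)/\varepsilon)$ records.

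### 1.2 Algorithm

Fix a subsampling algorithm $A$. For $j\ge0$, define the *optimal $j$-attack* by
$$K_j(S,y)\in\arg\min_{|K|\le j}\ \mathbb P_S(T\cap K=\emptyset\mid y),$$
with ties broken in a fixed order. For measurable $E\subseteq\mathcal Y$, let
$$R_j(S,E)=\mathbb P_S\big(y\in E,\ T\cap K_j(S,y)=\emptyset\big).$$
The minimization is done separately for each $y$. Therefore every $j$-attack $K$ and every $E$ satisfy
$$R_j(S,E)\le \mathbb P_S\big(y\in E,\ T\cap K=\emptyset\big).\tag{1}$$

Let $w$ be the distribution on $\{0,\dots,k\}$ with $w_j\propto e^{-\varepsilon|j-k/2|}$. Adjacent weights differ by a factor of at most $e^\varepsilon$. The normalizing constant is at least one, so $w_0=w_k\le\delta/2$.

On input $S$, *Propose-Trace-Release*, written $\mathrm{PTrR}_A$, proceeds as follows.

1. **Propose:** Run $A$ on $S$, obtaining the members $T$ and the output $y$.
2. **Trace:** Draw $J\sim w$ independently and compute $K_J(S,y)$.
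3. **Release:** If $K_J(S,y)\cap T=\emptyset$, output $y$. Otherwise output $\perp$.

**Theorem 4.** *For every subsampling algorithm $A$, the mechanism $\mathrm{PTrR}_A$ is $(\varepsilon,\delta)$-DP. Moreover, for every $S$ and every measurable $E\subseteq\mathcal Y$,*
$$R_k(S,E)\;\le\;\mathbb P\big(\mathrm{PTrR}_A(S)\in E\big)\;\le\;\mathbb P_S(y\in E).\tag{2}$$

*Proof.* The probability of releasing an output in $E$ is $\sum_j w_jR_j(S,E)$. For $j\le k$, a $j$-attack is also a $k$-attack, so (1) gives $R_k(S,E)\le R_j(S,E)\le\mathbb P_S(y\in E)$. This proves (2).

Let $S$ and $S'$ differ only in position $i$. The rule $y\mapsto K_j(S',y)\cup\{i\}$ accuses at most $j+1$ indices. On the event $i\notin T$, the pair $(T,y)$ has the same law under $S$ and under $S'$. Hence (1) gives
$$
\begin{aligned}
R_{j+1}(S,E)&\le \mathbb P_S\big(y\in E,\ i\notin T,\ T\cap K_j(S',y)=\emptyset\big)\\
&=\mathbb P_{S'}\big(y\in E,\ i\notin T,\ T\cap K_j(S',y)=\emptyset\big)\;\le\;R_j(S',E).
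\end{aligned}\tag{3}
$$
It follows that
$$\sum_{j=0}^kw_jR_j(S,E)\le w_0+\sum_{j=1}^kw_jR_{j-1}(S',E)\le\frac\delta2+e^\varepsilon\sum_{j=0}^kw_jR_j(S',E).$$

For the output $\perp$, apply (3) with $E=\mathcal Y$ and with $S$ and $S'$ exchanged:
$$\sum_{j=0}^kw_j\big(1-R_j(S,\mathcal Y)\big)\le w_k+\sum_{j=0}^{k-1}w_j\big(1-R_{j+1}(S',\mathcal Y)\big)\le\frac\delta2+e^\varepsilon\sum_{j=0}^kw_j\big(1-R_j(S',\mathcal Y)\big).$$
Every event has the form $E$ or $E\cup\{\perp\}$, so the two displays prove $(\varepsilon,\delta)$-DP. ∎

#### 1.2.1 Utility analysis for statistical estimation

Since privacy is automatic, applying the mechanism to a new problem takes three steps.

- Step 1: Choose any accurate randomized estimator.
- Step 2: Bound how much deleting one record can reduce the likelihood of its output, on typical data.
- Step 3: Run the estimator on a random subset of a larger pool, whose size is given by Theorem 7.

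Corollary 5.2 carries this out for an arbitrary vector-valued statistic.

### 1.3 Technical contributions and proof sketch

**One more accusation pays for one changed record.** This is inequality (3). An attacker facing $S$ can accuse the changed record and otherwise act as if facing $S'$. Randomizing the number of accusations then turns this shift into a multiplicative guarantee.

Shifts of this kind drive the shifted inverse mechanism [FDY22] and the privacy wrappers of [LRSS25, SS25], where they are applied to the value of a statistic. We apply the shift to the probability of each output. This is why the output space can be arbitrary and the released value needs no added noise. Subsampling followed by a stability test or an anonymity condition also appears in [ST13, GHLP12].

**From $k$ accusations to one.** An attacker can dilute the pool with fresh samples that it knows to be innocent. If the pool grows by a factor much larger than $k$, then with good probability every false accusation lands on a fresh sample. Any accusation that remains is correct (Lemma 3.1).

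**From resilience to escaping.** A record that was not used is accused with probability about $k/N$, by symmetry. Resilience transfers this bound to a record that was used (Lemma 3.2). Private algorithms are resilient, which gives the lower bound in Theorem 1.

## 2 Preliminary on differential privacy and tracing

The spaces $\mathcal X$ and $\mathcal Y$ are standard Borel, and algorithms and attacks are Markov kernels. The conditional probabilities $\mathbb P_S(T=t\mid y)$ then have a version that is jointly measurable in $(S,y)$. We fix one such version in Section 1.2.

**Definition 2.1** ([DMNS06]). An algorithm $M$ is $(\varepsilon,\delta)$-DP if $\mathbb P(M(S)\in E)\le e^\varepsilon\,\mathbb P(M(S')\in E)+\delta$ for all neighbors $S,S'$ and all measurable $E$.

DP is preserved by post-processing, and by running private algorithms on disjoint parts of the data. Iterating the definition shows that datasets differing in at most $c$ positions satisfy
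$$\mathbb P(M(S)\in E)\le e^{\varepsilon c}\big(\mathbb P(M(S')\in E)+\delta/\varepsilon\big).\tag{4}$$
We combine this with the bound
$$\mathbb E\,e^{\varepsilon c}=\big(1+p(e^\varepsilon-1)\big)^n\le e^{2\varepsilon np}\qquad\text{for }c\sim\mathrm{Bin}(n,p).\tag{5}$$

**Definition 2.2** (Statistical problem). A problem $\Pi$ is a family of *instances* $(P,G)$. Here $P$ is a distribution on $\mathcal X$, and $G\subseteq\mathcal Y$ is a measurable set of correct outputs. We write $n_{\rm priv}(s,\varepsilon,\delta)$ for the least $n\ge1$ such that some $(\varepsilon,\delta)$-DP algorithm, given $n$ i.i.d. samples from $P$, is correct with probability at least $s$ on every instance.

This includes losses that depend on unknown parameters, such as the Mahalanobis distance. It also includes contaminated distributions, testing and learning. An output $\perp$ can always be replaced by a fixed element of $\mathcal Y$.

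**Definition 2.3** (Tracing number). $N^*(s)$ is the least $N\ge1$ for which some subsampling algorithm with pool size $N$ satisfies
$$\mathbb P\big(y\in G,\ T\cap K=\emptyset\big)\ge s,\qquad S\sim P^N,$$
for every instance $(P,G)$ and every $1$-attack $K$. The attack may depend on the instance.

Both quantities are infinite if no such size exists.

**Definition 2.4** (Resilience of the likelihood). An algorithm $B$ on $m$ samples is *$(\Lambda,\tau)$-resilient at $P$* if, for each $\ell\in[m]$, there is a kernel $Q$ such that
$$\mathbb P\big((X,B(X))\in E\big)\le\Lambda\,\mathbb P\big((X,Q(X_{-\ell}))\in E\big)+\tau,\qquad X\sim P^m,$$
for all measurable $E\subseteq\mathcal X^m\times\mathcal Y$. The kernel may depend on $P$ and $\ell$.

Integrating over level sets extends this inequality from events to $[0,1]$-valued functions. An $(\varepsilon_0,\delta_0)$-DP algorithm is $(e^{\varepsilon_0},\delta_0)$-resilient at every $P$: let $Q$ run $B$ with a fixed record in position $\ell$.

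## 3 General statistical problems

### 3.1 Step 1: From many accusations to one

Let $A$ be a subsampling algorithm with pool size $N$, and let $N'\ge N$. Its *dilution* $A'$ takes a pool $S'$ of size $N'$, draws a uniformly random injection $\sigma:[N]\to[N']$, and runs $A$ on $(S'_{\sigma(1)},\dots,S'_{\sigma(N)})$. This is a subsampling algorithm with members $\sigma(T)$.

**Lemma 3.1.** *Let $K'$ be a $k$-attack on pools of size $N'$, and let $P$ be a distribution. There is a $1$-attack $K$ on pools of size $N$, depending only on $K'$ and $P$, with the following properties. For every subsampling algorithm $A$ and every measurable $G$, when pools are i.i.d. from $P$:*

*(a) $K$ accuses a non-member with probability at most $kN/N'$;*

*(b) $\mathbb P(y\in G,\ K\text{ accuses no one})\le\mathbb P(y\in G,\ A'\text{ escapes }K')$.*

*In particular,*
$$\mathbb P(y\in G,\ A'\text{ escapes }K')\ \ge\ \mathbb P(y\in G,\ A\text{ escapes }K)-kN/N'.\tag{6}$$

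*Proof.* Given $(S,y)$, the attack draws $\sigma$ and sets $S'_{\sigma(i)}=S_i$ for all $i$. It fills the other positions of $S'$ with fresh samples from $P$ and runs $K'$ on $(S',y)$. It accuses the smallest $i$ with $\sigma(i)\in K'$, if there is one.

In this experiment $S'\sim P^{N'}$ is independent of $(\sigma,T)$, so $(S',\sigma(T),y)$ is distributed as a run of $A'$. If $K$ accuses no one, then $K'$ misses $\sigma(T)$. This proves (b).

For (a), condition on $S'$, on $T$, and on the restriction of $\sigma$ to $T$. The pair $(y,K')$ is then independent of the rest of $\sigma$. For each $i\notin T$, the position $\sigma(i)$ is uniform on $[N']\setminus\sigma(T)$, so it lies in $K'$ with probability at most $k/(N'-|T|)$. If $|T|<N$, a union bound gives
$$\frac{k(N-|T|)}{N'-|T|}\le \frac{kN}{N'}.$$
If $|T|=N$, there are no non-members.

Finally, $A$ escapes $K$ only if $K$ accuses no one or accuses a non-member. This gives (6). ∎

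### 3.2 Step 2: Tracing under resilience

Let $B$ be an algorithm on $m$ samples, and let $N\ge m$. We write $B_N$ for the subsampling algorithm that draws a uniformly random tuple $I=(I_1,\dots,I_m)$ of distinct indices in $[N]$ and outputs $B(S_{I_1},\dots,S_{I_m})$. Its members are the entries of $I$.

**Lemma 3.2.** *If $B$ is $(\Lambda,\tau)$-resilient at $P$ and $S\sim P^N$, then every $j$-attack catches $B_N$ with probability at most*
$$m\Big(\frac{\Lambda j}{N-m+1}+\tau\Big).$$
*If $B$ is $(\varepsilon_0,\delta_0)$-DP, this bound holds with $\Lambda=e^{\varepsilon_0}$ and $\tau=\delta_0$ for every fixed pool $S$.*

*Proof.* Fix an attack $K$ and an index $\ell\in[m]$. Define $\varphi(x,y)$ as the probability that $I_\ell\in K(S,y)$ when $I$ is uniform, $S_I=x$, and the other records are fresh samples from $P$. By resilience,
$$\mathbb P(I_\ell\in K)=\mathbb E\,\varphi(X,B(X))\le\Lambda\,\mathbb E\,\varphi(X,Q(X_{-\ell}))+\tau.$$

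In the experiment on the right, $S\sim P^N$ is independent of $I$, and $y$ is generated from $S$ and $I_{-\ell}$ alone. Given $(S,I_{-\ell},y,K)$, the index $I_\ell$ is therefore uniform on $N-m+1$ positions. So the expectation on the right is at most $j/(N-m+1)$. Summing over $\ell$ proves the first claim.

For the second claim, fix $S$ and $I$, and use DP to replace the $\ell$-th input of $B$ by a fixed record. The new output is again generated from $S$ and $I_{-\ell}$ alone. Averaging over $I$ gives the same bound. ∎

### 3.3 Step 3: Near-optimal guarantees

**Theorem 5.** *For every problem, every $s\in(0,1)$ and every $0<\gamma<\min\{s,1-s\}$,*
$$\frac\gamma8\,\min\Big\{N^*(s-\gamma),\ \frac1\delta\Big\}\;\le\;n_{\rm priv}(s,\varepsilon,\delta)\;\le\;\Big\lceil\frac k\gamma\Big\rceil\,N^*(s+\gamma).$$

*Proof.* For the upper bound, assume $N=N^*(s+\gamma)$ is finite and let $A$ attain it. Let $A'$ be the dilution of $A$ to size $N'=\lceil k/\gamma\rceil N$, and let $K'$ be the optimal $k$-attack on $A'$. By Theorem 4, $\mathrm{PTrR}_{A'}$ is $(\varepsilon,\delta)$-DP. On any instance $(P,G)$, inequalities (2) and (6) show that it is correct with probability at least
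$$\mathbb P(y\in G,\ A'\text{ escapes }K')\ge(s+\gamma)-kN/N'\ge s.$$

For the lower bound, let $n=n_{\rm priv}(s,\varepsilon,\delta)$. There is nothing to prove if $n>\gamma/(2\delta)$. Otherwise, let $B$ attain $n$, and put $N=n+\lceil2en/\gamma\rceil\le8n/\gamma$. By Lemma 3.2, a $1$-attack catches $B_N$ with probability at most
$$\frac{en}{N-n+1}+n\delta\le\gamma.$$
Since $B_N$ is correct with probability at least $s$, we get $N^*(s-\gamma)\le8n/\gamma$. ∎

The lower bound gains a factor $1/\varepsilon$ for distribution-free estimation, once the tracing number exceeds the sample size of the plug-in estimator. Let $\theta$ map every distribution on $\mathcal X$ to a point of a metric space $(\mathcal Y,\rho)$. Let $\Pi_\alpha$ be the problem of estimating $\theta(P)$ to within $\alpha$, for all $P$.

**Proposition 3.3** (Dependence on $\varepsilon$). *Let $0<\gamma<s/2$ and $m_0\ge1$. Suppose that for all $P$ and all $m\ge m_0$, the empirical distribution $\hat P_m$ satisfies $\rho(\theta(\hat P_m),\theta(P))\le\alpha$ with probability at least $1-\gamma$. Let $N^*$ be the tracing number of $\Pi_{2\alpha}$ at level $s-2\gamma$. If $36m_0/\gamma\le N^*\le\varepsilon/\delta$, then $\Pi_\alpha$ has*
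$$n_{\rm priv}(s,\varepsilon,\delta)\ge\frac{\gamma N^*}{72\,\varepsilon}.$$

The next result shows that Theorem 5 cannot be sharpened in general.

**Proposition 3.4** (Optimality).

*(a) For every integer $q\ge1$ there is a problem with $N^*(0.99)\le100q$ and*
$$n_{\rm priv}(1/2,\varepsilon,\delta)\ge\frac{q\log(1/\delta)}{4\varepsilon}\qquad\text{whenever }\delta\le\Big(\frac{\varepsilon}{2q}\Big)^2.$$

*(b) For every integer $c\ge2$ and all sufficiently large $q$, there is a problem such that, at $\varepsilon=q^{-1/2}$,*
$$n_{\rm priv}(0.99,\varepsilon,q^{-c})=O(q\log q),\qquad n_{\rm priv}(1/2,\varepsilon,q^{-3c-1})=\Omega\Big(\frac{q^{3/2}\log q}{c}\Big).$$

In part (b), a polynomial change in $\delta$ multiplies the sample complexity by $\Omega(1/\varepsilon)$. So for small $\varepsilon$, no quantity independent of $\delta$ characterizes all problems up to logarithmic factors. Both propositions are proved in Appendix A.

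## 4 Fingerprinting codes

### 4.1 One attack against all algorithms

So far the attack has been tailored to the algorithm. In a fingerprinting code, the data distribution and the attack are chosen first, and they must work against every coalition.

**Theorem 6.** *Let $\mathcal X$ and $\mathcal Y$ be finite, let $\gamma\in(0,1)$, and suppose that $n_{\rm priv}(s,\varepsilon,\delta)>\lceil k/\gamma\rceil N$. Then there is a finitely supported distribution over triples $(P,G,K)$, with $(P,G)\in\Pi$ and $K$ a $1$-attack, that has the following properties. Draw a triple and then a pool $S\sim P^N$. For every coalition $T\subseteq[N]$ and every algorithm that computes $y$ from $S_T$:*

- *(Soundness) $K$ accuses a user outside $T$ with probability at most $\gamma$.*
- *(Completeness) The probability that $y\in G$ and $K$ accuses no one is less than $s$.*

*Proof.* Put $N'=\lceil k/\gamma\rceil N$. Every subsampling algorithm with pool size $N'$ is a mixture of the finitely many deterministic ones, so we identify these algorithms with points of a simplex. For an instance $(P,G)$ and a $k$-attack $K'$, the payoff
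$$u(A;P,G,K')=\mathbb P(y\in G,\ A\text{ escapes }K')$$
is an affine function on this simplex.

For each $A$, the mechanism $\mathrm{PTrR}_A$ is private and uses $N'$ samples. By hypothesis, it is correct with probability less than $s$ on some instance. By (2), that instance and the optimal $k$-attack on $A$ have payoff less than $s$.

The open sets $\{A:u(A;P,G,K')<s\}$ therefore cover the simplex. Choose a finite subcover. The minimum payoff over these finitely many triples is continuous in $A$, so its maximum over the simplex is less than $s$. By von Neumann's minimax theorem, some distribution over the triples has expected payoff less than $s$ against every $A$.

Now replace each $K'$ by the $1$-attack of Lemma 3.1. Part (a) of that lemma gives soundness. Part (b), applied to the coalition's algorithm and its dilution, gives completeness. ∎

Conversely, such a code shows that $N^*(s+\gamma)>N$. It also traces algorithms with smaller pools, because the attack can fill the missing positions with fresh samples. Theorem 5 then turns the code back into a lower bound for DP. Thus the fingerprinting method recovers every lower bound up to a factor $O(\log(1/\delta)/\varepsilon)$.

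### 4.2 Tracing with high probability

For a fixed algorithm, no finiteness assumption is needed, and the attack succeeds almost as often as the algorithm does.

**Corollary 4.1.** *Let $A$ be a subsampling algorithm with pool size $N$ that is wrong with probability at most $\beta\in(0,1/80)$ on every instance. Suppose that*
$$n_{\rm priv}(0.95,\varepsilon,\delta)>\Big\lceil\frac1{10\beta}\Big\rceil\Big\lceil\frac k{40\beta}\Big\rceil N.$$
*Then on some instance, some $1$-attack catches $A$ with probability at least $1-80\beta$.*

*Proof.* Suppose not, and dilute $A$ to size $\lceil k/(40\beta)\rceil N$. Fix an instance. By (2), and by (6) with $G=\mathcal Y$, the mechanism $\mathrm{PTrR}_{A'}$ releases an output with probability $p\ge40\beta$. By (2), it releases a wrong output with probability at most $\beta$.

Run it on $\lceil1/(10\beta)\rceil$ disjoint pools and return the first released output. This is $(\varepsilon,\delta)$-DP. Nothing is released with probability at most $e^{-4}$. The first released output is wrong with probability at most $\beta/p\le1/40$. The total is less than $0.05$, which contradicts the hypothesis. ∎

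We apply this to a lower bound proved by Ramsey theory. Alon, Livni, Malliaris and Moran [ALMM19] showed that there is a constant $c_0>0$ with the following property. No class of infinite Littlestone dimension has an $n$-sample PAC learner with error $1/16$ and confidence $15/16$ that is $(0.1,\,c_0/(n^2\log n))$-DP.

**Corollary 4.2.** *Consider a class of infinite Littlestone dimension over a countable domain. Let $B$ be an $m$-sample learner that has error at most $1/16$ with probability at least $1-\beta$ on every realizable distribution, where $0<\beta<1/80$. For every $N\ge m$, there is a realizable distribution on which a $1$-attack catches $B_N$ with probability at least $1-80\beta$.*

*Proof.* Fix $N$ and $\beta$, and take $\varepsilon=0.1$. The sample size $n$ on the right side of Corollary 4.1 is $O(\log(1/\delta))$. For small enough $\delta$ we have $\delta\le c_0/(n^2\log n)$, so the cited lower bound verifies the hypothesis of that corollary. ∎

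## 5 Privacy on typical data

**Theorem 7.** *Let $B$ be any algorithm on $m$ samples, let $\Lambda\ge1$ and $\gamma\in(0,1)$, and put*
$$N=m+\lceil\Lambda mk/\gamma\rceil.$$
*Then $\mathrm{PTrR}_{B_N}$ is $(\varepsilon,\delta)$-DP on all inputs. For every $P$ at which $B$ is $(\Lambda,\tau)$-resilient, its output on $S\sim P^N$ is within total variation distance $\gamma+m\tau$ of $B(X)$, where $X\sim P^m$.*

*Proof.* Privacy is Theorem 4. The proposed output has the law of $B(X)$, and it is released unless the mechanism aborts. By (2), the abort probability is at most the success probability of the optimal $k$-attack. By Lemma 3.2, this is at most $\gamma+m\tau$. ∎

### 5.1 Reducing $\delta$

Using the second part of Lemma 3.2 in the same proof gives a guarantee for each dataset.

**Corollary 5.1.** *Let $B$ be $(1,\delta_0)$-DP on $m$ samples. For all $\varepsilon,\delta$ and $\gamma\in(0,1)$, there is an $(\varepsilon,\delta)$-DP algorithm on $O(m\log(1/\delta)/(\gamma\varepsilon))$ samples with the following property. On every dataset, its output is within total variation distance $\gamma+m\delta_0$ of the output of $B$ on a random subsample of size $m$.*

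Because the guarantee holds for every dataset, it also applies to adversarially corrupted data.

The requirement that $m\delta_0$ be small cannot be dropped. Publishing one random record out of $m$ is $(0,1/m)$-DP. It solves the problem in Proposition 3.4(a) for every $q$, while the cost of that problem at small $\delta$ grows with $q$.

### 5.2 Calibrating noise to typical sensitivity

Smooth sensitivity [NRS07] and Propose-Test-Release must control a statistic on adversarial modifications of the data. The next corollary needs only its sensitivity to resampling one record of a typical dataset. Write $X^{(\ell)}$ for $X$ with its $\ell$-th entry replaced by a fresh sample from $P$.

**Corollary 5.2.** *Let $f:\mathcal X^m\to\mathbb R^d$ be measurable, and let $\Delta>0$ and $\gamma\in(0,1/2]$. Put $\sigma^2=8\Delta^2\log(m/\gamma)$. There is an $(\varepsilon,\delta)$-DP algorithm on $O(m\log(1/\delta)/(\gamma\varepsilon))$ samples with the following property. Whenever $P$ satisfies*
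$$\mathbb P\big(\|f(X)-f(X^{(\ell)})\|_2>\Delta\big)\le\gamma/m\qquad\text{for all }\ell\in[m],$$
*its output is within total variation distance $3\gamma$ of $f(X)+\mathcal N(0,\sigma^2I_d)$, where $X\sim P^m$.*

*Proof.* Let $B(X)=f(X)+\mathcal N(0,\sigma^2I_d)$, and let $Q(X_{-\ell})=B(X^{(\ell)})$. Condition on a pair $(X,X^{(\ell)})$ with $\|f(X)-f(X^{(\ell)})\|_2\le\Delta$.

Under $B(X)$, the log-likelihood ratio of the two Gaussians has law $\mathcal N(u^2/2,u^2)$ with $u\le\Delta/\sigma\le1$. It exceeds $1$ with probability at most $e^{-\sigma^2/(8\Delta^2)}=\gamma/m$. The remaining pairs have probability at most $\gamma/m$. So $B$ is $(e,2\gamma/m)$-resilient at $P$, and Theorem 7 applies. ∎

The overhead in samples does not depend on $d$, and $f$ may behave arbitrarily on atypical data.

## 6 Conclusion

At constant $\varepsilon$, and up to a factor $\log(1/\delta)$, a statistical problem can be solved privately exactly when it can be solved without being traced. For upper bounds, it is enough to analyze the deletion of one record from typical data. For lower bounds, it is enough to look for a membership attack.

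Two questions remain. First, the mechanism needs the optimal attack, which is expensive to compute. It would be useful to know when an efficient attack can take its place. Second, the obstruction at small $\varepsilon$ in Proposition 3.4(b) is a search problem with many unrelated correct answers. A characterization for all $\varepsilon$ may still be possible for general estimation problems with a metric loss.

## Appendix A: Proofs of the lower bounds

### A.1 Proof of Proposition 3.3

Suppose that an $(\varepsilon,\delta)$-DP algorithm $M$ solves $\Pi_\alpha$ with probability $s$ from $n<\gamma N^*/(72\varepsilon)$ samples. Put $m=\max\{m_0,\lceil\varepsilon n\rceil\}$. Since $1\le m_0\le\gamma N^*/36$, we have $m\le\gamma N^*/24$.

Define an algorithm $B$ on $m$ samples as follows. It draws $u\in[m]^n$ uniformly and outputs $M(X_{u_1},\dots,X_{u_n})$. Given $X$, the input of $M$ is i.i.d. from $\hat P_m$. By the triangle inequality, $B$ solves $\Pi_{2\alpha}$ with probability at least $s-\gamma$.

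Fix $\ell\in[m]$, and let $c(u)$ count the occurrences of $\ell$ in $u$. By (5),
$$\Lambda_0:=\mathbb E\,e^{\varepsilon c(u)}\le e^{2\varepsilon n/m}<8.$$
Let $Q$ draw $u$ with probability proportional to $e^{\varepsilon c(u)}$, and run $M$ with every copy of $X_\ell$ replaced by a fixed record. This kernel uses only $X_{-\ell}$. Applying (4) for each $(X,u)$ and averaging gives
$$\mathbb P\big((X,B(X))\in E\big)\le\Lambda_0\,\mathbb P\big((X,Q(X_{-\ell}))\in E\big)+\Lambda_0\,\delta/\varepsilon.$$
So $B$ is $(8,8\delta/\varepsilon)$-resilient at every $P$.

Take $N=m+\lceil16m/\gamma\rceil\le18m/\gamma$. By Lemma 3.2 and $\delta/\varepsilon\le1/N^*$, a $1$-attack catches $B_N$ with probability at most $\gamma/2+8m/N^*\le\gamma$. Hence $N^*\le18m/\gamma\le\frac34N^*$, a contradiction. ∎

### A.2 Proof of Proposition 3.4

Fix $1\le D\le q$, and call the $D$-element subsets of $[q]$ *edges*. An instance is a labeling $\lambda$ of the edges by positive integers. The record of a vertex $v\in[q]$ consists of $v$ and the labels of all edges containing $v$. The distribution $P_\lambda$ is uniform on these $q$ records. The correct outputs are the pairs $(e,\lambda(e))$, where $e$ is any edge.

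**A lower bound for every $D$.** Let $M$ be $(\varepsilon,\delta)$-DP on $n$ samples and correct with probability at least $1/2$. Draw the labels independently and uniformly from $[L]$.

Fix an edge $e$ and condition on the sequence of sampled vertices. Let $c_e$ count the samples whose vertex lies in $e$, so that $c_e\sim\mathrm{Bin}(n,D/q)$. Replacing these samples by a fixed record gives a dataset independent of $\lambda(e)$. On that dataset, $M$ outputs $(e,\lambda(e))$ with probability at most $1/L$. By (4) and (5),
$$\mathbb P\big(M\text{ outputs }(e,\lambda(e))\big)\le \exp(2\varepsilon Dn/q)\,\big(1/L+\delta/\varepsilon\big).$$
Summing over at most $q^D$ edges and letting $L\to\infty$ gives
$$n\ge\frac q{2D\varepsilon}\,\log\frac{\varepsilon}{2\delta q^D}.\tag{7}$$

**Part (a).** Take $D=1$. For $\delta\le(\varepsilon/2q)^2$, inequality (7) gives the stated lower bound.

The algorithm that publishes its single sample is always correct. It is $(q,0)$-resilient at $P_\lambda$, with $Q$ publishing a fresh sample. By Lemma 3.2, a $1$-attack catches it in a pool of size $100q$ with probability at most $0.01$.

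**Part (b).** Take $D=3c$ and $\varepsilon=q^{-1/2}$. For $\delta=q^{-3c-1}$, inequality (7) gives $n\ge q^{3/2}\log(\sqrt q/2)/(6c)$.

It remains to give an algorithm for $\delta=q^{-c}$. Let $n=\lceil q\log(100q)\rceil$. Call a dataset *complete* if its set of records is exactly the support of some $P_\lambda$. That labeling $\lambda$ is then unique. Let $r(S)$ be the Hamming distance from $S$ to the complete datasets, and let $\lambda_S$ be the labeling of a nearest one, chosen by a fixed rule.

The algorithm draws $J\sim w$ as in Section 1.2. If $r(S)\le J$, it outputs $(e,\lambda_S(e))$ for a uniformly random edge $e$. Otherwise it outputs $\perp$. A sample from $P_\lambda^n$ contains all $q$ records with probability at least $1-q\exp(-n/q)\ge0.99$, and the output is then correct.

For privacy, let $S$ and $S'$ be neighbors. Since $|r(S)-r(S')|\le1$, the properties of $w$ show that the bit $\mathb1\{r(S)\le J\}$ is $(\varepsilon,\delta/2)$-DP.

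If $r(S)>k$, the labeling $\lambda_S$ is never used. Otherwise, the two chosen complete datasets differ in at most $2k+2$ positions. So at most $2k+2$ vertices have different records under $\lambda_S$ and $\lambda_{S'}$. The labels of an edge can differ only if all its vertices are among these. Since $k=O(c\sqrt q\log q)$, the fraction of such edges is at most
$$\Big(\frac{2k+2}q\Big)^{3c}\le\frac\delta2$$
for large $q$.

Thus using $\lambda_{S'}$ in place of $\lambda_S$ changes the output law on $S$ by at most $\delta/2$ in total variation. After this change, the outputs on $S$ and $S'$ are the same post-processing of the bit. The algorithm is therefore $(\varepsilon,\delta)$-DP. ∎
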